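\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\bm}{\mathbf{m}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Per}{\operatorname{Per}}
\newcommand{\spt}{\operatorname{spt}}
\newcommand{\conv}{\operatorname{conv}}
\newcommand{\ind}{\operatorname{ind}}

\begin{document}
\title{Smoothing the cones over Lawson surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the cone over each Lawson surface $\xi_{m,k}\subset\bS^3$ is a multiplicity one limit of smooth embedded minimal hypersurfaces in the unit ball of $\R^4$, all with boundary $\xi_{m,k}$. The same holds for every regular minimal hypercone in dimensions four to seven that minimizes area among hypersurfaces sharing a finite group of its symmetries. The approximating hypersurfaces come from an equivariant min-max procedure.
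\end{abstract}
\maketitle

\section{Introduction}

It is a basic problem to decide which singular minimal hypersurfaces are limits of smooth ones. The first case to consider is a cone $C\subset\R^{n+1}$ over a smooth closed embedded minimal hypersurface $\Gamma\subset\bS^n$. If $C$ minimizes area, Hardt--Simon \cite{HS} proved that each side of $C$ is foliated by smooth minimizers converging to it. When $n\le 6$, however, every non-flat cone is unstable by Simons \cite{Sim}, and the Morse index of any smooth approximation must tend to infinity. Minimization is then of no use. The perturbation theory of Caffarelli--Hardt--Simon \cite{CHS} deforms the cone but keeps its singular point. White \cite{Wh} found a mod $2$ obstruction to smooth approximation, but it vanishes for these cones.

To our knowledge, unstable cones have been smoothed only when the equation reduces to an ODE, as in the work of Hsiang \cite{Hs}, Ferus--Karcher \cite{FK} and Alencar \cite{Al}. In $\R^4$ this covers just one cone, the cone over the Clifford torus. On the other hand, Lawson \cite{La} showed in 1970 that $\bS^3$ contains embedded minimal surfaces $\xi_{m,k}$ of every genus $mk$. Can the cone over a minimal surface of higher genus be smoothed? The main result of this paper (Theorems \ref{main} and \ref{lawson}) is that it can, for every Lawson surface.

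We first fix notation. Let $B$ be the open unit ball of $\R^{n+1}$. Let $\Gamma\subset\bS^n=\partial B$ be a closed embedded minimal hypersurface other than an equator. It is connected by Frankel's theorem. Let $C$ be the cone over $\Gamma$, let $\Omega_0$ be one of the two components of $\R^{n+1}\setminus C$, and put
$$\bm=\cH^n(C\cap B)=\tfrac1n\cH^{n-1}(\Gamma).$$
Throughout, $G\subset O(n+1)$ is a finite group preserving $\Gamma$ and containing an element $\rho$ that exchanges the two sides of $C$. Set $\chi(g)=1$ if $g\Omega_0=\Omega_0$ and $\chi(g)=-1$ otherwise, and let $G_0=\ker\chi$. A function $u$ is \emph{alternating} if $u\circ g=\chi(g)u$ for all $g\in G$. A set $\Omega$ is alternating if $2\cdot\mathbf 1_\Omega-1$ is.

\begin{definition}\label{gmin}
The cone $C$ is \emph{$G$-minimizing} if $\Per(\Omega;B_2)\ge\Per(\Omega_0;B_2)$ for every alternating set $\Omega$ that agrees with $\Omega_0$ outside $B$.
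\end{definition}

We can now state our results.

\begin{theorem}\label{main}
Let $3\le n\le 6$ and suppose that $C$ is $G$-minimizing. Then there is a sequence of smooth compact connected embedded minimal hypersurfaces $\Sigma_i\subset\overline B$ with the following properties:
\begin{enumerate}[label=\alph*.]
\item $\Sigma_i$ is $G_0$-invariant and $\partial\Sigma_i=\Gamma$.
\item $\Sigma_i$ converges to $C\cap\overline B$ as varifolds with multiplicity one, and smoothly away from the origin.
\item The Morse index of $\Sigma_i$ tends to infinity. In particular $\Gamma$ bounds infinitely many smooth embedded minimal hypersurfaces.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{lawson}
For all $m,k\ge1$, the cone over $\xi_{m,k}$ is $G$-minimizing, where $G$ is the group generated by the half-turns in Lawson's construction. Hence the conclusions of Theorem \ref{main} hold for it.
\end{theorem}

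Thus every positive genus occurs as the link of an isolated singularity in a multiplicity one limit of smooth embedded minimal hypersurfaces of $\R^4$.

\begin{remark}
There is no conflict between being $G$-minimizing and being unstable. The first Jacobi eigenfunction of $\Gamma$ pushes $C$ to one side, so it destroys the symmetry $\rho$. The $\Sigma_i$ are constructed with symmetry group $G_0$ only, and the lost symmetry is what drives the min-max argument.
\end{remark}

\begin{remark}
Theorem \ref{main} is an analog of the approximation statement of Hardt--Simon. We do not obtain a complete hypersurface asymptotic to $C$, and we do not determine the topology of $\Sigma_i$. See Section \ref{further}.
\end{remark}

Equivariant min-max theory was proposed by Pitts--Rubinstein \cite{PR}. It was carried out for finite groups acting on three-manifolds by Ketover \cite{Ke}, and for actions of cohomogeneity three by Wang--Wang--Zhou \cite{WWZ}. We use two principles from \cite{Ke}: equivariant critical points are critical (following Palais \cite{Pa}), and equivariant stability implies stability. Side-exchanging symmetries also appear in the recent work of Qin--Wang--Zhou \cite{QWZ} on Chern's spherical Bernstein problem. There the symmetry is imposed on the solution, whereas here it is broken. We work with the Allen--Cahn approximation, as in Guaraco \cite{Gu} and Gaspar--Guaraco \cite{GG}. The topological mechanism is the one behind Clark's theorem \cite{Cl} on critical values of even functionals.

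The paper is organized as follows. Section 2 explains the argument. In Section 3 we produce critical points of bounded index at levels close to $\bm$. In Section 4 we show that such critical points are close to the cone. In Section 5 we prove regularity and complete the proof of Theorem \ref{main}. In Section 6 we treat the Lawson surfaces.

\section{The main difficulties}

Among $G_0$-invariant hypersurfaces with boundary $\Gamma$, the symmetry $\rho$ acts as an involution. If $C$ is $G$-minimizing, this involution has no fixed point with area below $\bm$. By compactness, the set of hypersurfaces of area less than $\bm-\eta$ then admits an odd map to a sphere of finite dimension. By the Borsuk--Ulam theorem this set cannot be highly connected. The whole space is contractible, so there must be a critical point of finite index above the level $\bm-\eta$. Finite index gives smoothness when $n\le6$.

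It remains to see that this critical point is near $C$. Every minimal hypersurface bounded by $\Gamma$ has area at most $\bm$, and equality means that its conormal is radial. One would like to conclude by unique continuation. But the limit as $\eta\to0$ has no index bound, so it is only a stationary varifold. Unique continuation fails for these, since a sheet can split at a triple junction. We recover it from a parity argument and the convexity of spheres.

So three facts are needed:
\begin{enumerate}
\item For each $\eta>0$ there are critical points of bounded index above level $\bm-\eta$.
\item Critical points with level tending to $\bm$ converge to $C$.
\item Bounded \emph{equivariant} index implies regularity.
\end{enumerate}

\section{The equivariant min-max problem}

\subsection{The Allen--Cahn energy}
Fix a smooth even function $W$ with $W(s)=\frac14(1-s^2)^2$ for $|s|\le2$, with $W'>0$ on $(1,\infty)$, and with $W''$ a positive constant for large $|s|$. Let $\sigma=\int_{-1}^1\sqrt{2W}$ and set
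$$e=\frac1\sigma\Big(\frac\eps2|\nabla u|^2+\frac{W(u)}\eps\Big),\qquad
\xi=\frac1\sigma\Big(\frac\eps2|\nabla u|^2-\frac{W(u)}\eps\Big).$$
Write $E_\eps(u;U)=\int_Ue$ and $E_\eps(u)=E_\eps(u;B)$. The Euler--Lagrange equation is
\begin{equation}\label{ac}
\eps^2\Delta u=W'(u),
\end{equation}
and the second variation is a positive multiple of
$$Q_u(\phi)=\int\eps^2|\nabla\phi|^2+W''(u)\phi^2 .$$
We call $u$ \emph{stable} in $U$ if $Q_u\ge0$ on $H^1_0(U)$. Let $V(u)$ be the $n$-varifold with weight $\frac\eps\sigma|\nabla u|^2dx$ and planes $(\nabla u)^\perp$. We use the following known results.

\begin{theorem}\label{known}
Let $U$ be a bounded Lipschitz domain, let $\eps_j\to0$, and suppose $\sup_jE_{\eps_j}(u_j;U)<\infty$. After passing to a subsequence:
\begin{enumerate}
\item \textup{(Modica \cite{Mo2})} $u_j\to2\cdot\mathbf 1_\Omega-1$ in $L^1(U)$ for some set $\Omega$, and $\Per(\Omega;U')\le\liminf E_{\eps_j}(u_j;U')$ for all open $U'\subset U$.
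\item \textup{(Hutchinson--Tonegawa \cite{HT})} If $u_j$ solves \eqref{ac} and $|u_j|\le1$, then $V(u_j)$ converges in $U$ to a stationary integral varifold $V$. Its multiplicity is odd a.e.\ on $\partial^*\Omega$ and even a.e.\ elsewhere.
\item \textup{(Tonegawa--Wickramasekera \cite{TW})} If in addition $u_j$ is stable in $U$ and $n\le6$, then $\spt V$ is a smooth embedded stable minimal hypersurface in $U$.
\end{enumerate}
\end{theorem}

\subsection{Boundary values}
Let $d$ be a smooth alternating function on $\bS^n$ that vanishes only on $\Gamma$, is positive in $\Omega_0$, and equals the signed distance to $\Gamma$ near $\Gamma$. Let $\zeta$ be an even cutoff function equal to $1$ on $[-\frac12,\frac12]$ and supported in $(-1,1)$. Put
$$q_\eps(t)=\zeta(t/\sqrt\eps)\tanh\big(t/\sqrt2\eps\big)+\big(1-\zeta(t/\sqrt\eps)\big)\operatorname{sign}t,$$
$$\hat u_\eps(x)=q_\eps\big(|x|\,d(x/|x|)\big),\qquad g_\eps=\hat u_\eps|_{\bS^n}.$$
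These functions are alternating. For small $\eps$ we have $g_\eps=\pm1$ outside the $\sqrt\eps$-neighborhood of $\Gamma$. Let $e^\partial$ be the energy density of $g_\eps$ on $\bS^n$. By the coarea formula, as $\eps\to0$,
\begin{equation}\label{data}
e^\partial\,d\cH^n\rightharpoonup\cH^{n-1}\llcorner\Gamma,\qquad
e(\hat u_\eps)\,dx\rightharpoonup\cH^n\llcorner C\ \text{ on }\R^{n+1}\setminus\{0\}.
\end{equation}

Let $H_\eps$ be the affine space of $G_0$-invariant functions in $H^1(B)$ with trace $g_\eps$. On $H_\eps$ the functional $E_\eps$ is $C^2$ and coercive, it satisfies the Palais--Smale condition, and its Hessian is Fredholm. The formula
$$\iota u=-u\circ\rho$$
defines an involution of $H_\eps$ preserving $E_\eps$.

At a $G_0$-invariant function, the first variation takes the same value on a test function and on its $G_0$-average. Hence critical points of $E_\eps|_{H_\eps}$ solve \eqref{ac}. They are smooth on $\overline B$, and $|u|<1$ in $B$ by the maximum principle. From now on \emph{solution} means such a critical point. We write $\ind_0u$ for its Morse index in $H_\eps$, that is, the index of $Q_u$ on $G_0$-invariant functions in $H^1_0(B)$.

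\subsection{Critical points of bounded index}
The hypothesis on $C$ is used only in the next lemma.

\begin{lemma}\label{odd}
For each $\eta>0$ there are $k\in\mathbb N$, $\eps_0>0$ and $G$-invariant functions $\psi_1,\dots,\psi_k\in C(\overline B)$ such that
$$L(u)=\Big(\int_Bu\psi_1,\dots,\int_Bu\psi_k\Big)\ne0$$
whenever $\eps<\eps_0$, $u\in H_\eps$ and $E_\eps(u)<\bm-\eta$. Moreover $L(\iota u)=-L(u)$.
\end{lemma}

\begin{proof}
The last assertion follows from the invariance of the $\psi_i$. Let $\psi_1,\psi_2,\dots$ be dense among the $G$-invariant continuous functions. If the lemma fails, there are $\eps_j\to0$ and $u_j\in H_{\eps_j}$ with $E_{\eps_j}(u_j)<\bm-\eta$ and $\int_Bu_j\psi_i=0$ for $i\le j$. Extend $u_j$ to $B_2$ by $\hat u_{\eps_j}$. By Theorem \ref{known}(1) and \eqref{data}, a subsequence converges to $u=2\cdot\mathbf 1_\Omega-1$. Here $\Omega$ is $G_0$-invariant, agrees with $\Omega_0$ outside $B$, and satisfies
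$$\Per(\Omega;B_2)\le\Per(\Omega_0;B_2)-\eta .$$
On $B$ the function $u+u\circ\rho$ is $G$-invariant and orthogonal to every $\psi_i$, so it vanishes. Thus $\Omega$ is alternating, contradicting Definition \ref{gmin}.
\end{proof}

We recall the standard index bound for min-max critical points (Lazer--Solimini \cite{LS}; see \cite[Chapter 10]{Gh}). Let $E$ be a $C^2$ functional on a Hilbert space $H$ that satisfies the Palais--Smale condition and has Fredholm Hessian. Given a continuous map $h:\partial D^j\to H$, let $c$ be the infimum of $\max E$ over all continuous extensions of $h$ to the disk $D^j$. If $c>\max E\circ h$, then $E$ has a critical point at level $c$ with Morse index at most $j$.

\begin{proposition}\label{minmax}
Let $\eta$, $k$, $\eps_0$ be as in Lemma \ref{odd}. For each $\eps<\eps_0$ there is a solution $u$ with
$$E_\eps(u)\ge\bm-\eta\qquad\text{and}\qquad\ind_0u\le k .$$
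\end{proposition}

\begin{proof}
Suppose not, and let $X=\{u\in H_\eps: E_\eps(u)<\bm-\eta\}$. For $j=0,\dots,k$ we construct continuous maps $h_j:\bS^j\to X$ with $h_j(-p)=\iota h_j(p)$.

A global minimizer $u$ of $E_\eps$ on $H_\eps$ has index zero, so it lies in $X$. The pair $u,\iota u$ defines $h_0$. Given $h_{j-1}$ with $j\le k$, let $c$ be the min-max value of its extensions to $D^j$. If $c\ge\bm-\eta$, then $c>\max E_\eps\circ h_{j-1}$, and there is a solution at level $c$ with index at most $j$. We have assumed that there is none. So $h_{j-1}$ extends to a map from the upper hemisphere of $\bS^j$ into $X$. Extending to the lower hemisphere by $\iota$ gives $h_j$.

Now $L\circ h_k:\bS^k\to\R^k$ is odd and has no zero. This contradicts the Borsuk--Ulam theorem.
\end{proof}

\section{Convergence to the cone}

\subsection{The Pohozaev identity}
For a solution $u$, the tensor
$$T=e\,I-\frac\eps\sigma\nabla u\otimes\nabla u=\frac\eps\sigma\big(|\nabla u|^2I-\nabla u\otimes\nabla u\big)-\xi I$$
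is divergence free. Put $\beta=\frac\eps{2\sigma}(\partial_ru)^2$ on $\partial B$. For every $C^1$ vector field $X$ the divergence theorem gives
\begin{equation}\label{stress}
\int_BT:DX=\int_{\partial B}(e^\partial-\beta)\langle X,x\rangle-\frac\eps\sigma\,\partial_ru\,\langle\nabla^{\bS^n}g_\eps,X\rangle .
\end{equation}
Since $\operatorname{tr}T=ne-\xi$, the choice $X=x$ yields
\begin{equation}\label{poho}
nE_\eps(u)+\int_B\xi^-+\int_{\partial B}\beta=\int_{\partial B}e^\partial+\int_B\xi^+ .
\end{equation}
To use this identity we must control $\xi^+$ up to the boundary.

\begin{lemma}\label{upper}
As $\eps\to0$, uniformly over all solutions, $\int_B\xi^+\to0$ and
$$nE_\eps(u)+\int_B|\xi|+\int_{\partial B}\beta\le n\bm+o(1).$$
\end{lemma}

\begin{proof}
Elliptic estimates at scale $\eps$ give $\eps|\nabla u|\le c$ on $\overline B$, and so $e\le c/\eps$. Fix $\tau\in(0,1]$.

\emph{Step 1: There is $\Lambda=\Lambda(\tau)$ such that $\xi\le\tau e$ on $\{|x|\le1-\Lambda\eps\}$.}

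Otherwise there are solutions $u_j$ and points $x_j$ with $(1-|x_j|)/\eps_j\to\infty$ such that $U_j(y)=u_j(x_j+\eps_jy)$ satisfies
\begin{equation}\label{bad}
\tfrac12|\nabla U_j(0)|^2>(1+\tau)W(U_j(0)).
\end{equation}
If $U_j(0)$ stays away from $\pm1$, a subsequence converges to a bounded entire solution of $\Delta U=W'(U)$. This violates Modica's inequality $\frac12|\nabla U|^2\le W(U)$ \cite{Mo1}.

So we may assume $U_j(0)\to1$. The positive functions $v_j=(1-U_j)/(1-U_j(0))$ satisfy $\Delta v_j=U_j(1+U_j)v_j$. By the Harnack inequality a subsequence converges to a positive entire solution of $\Delta v=2v$ with $v(0)=1$. By \eqref{bad}, $|\nabla v(0)|^2\ge2(1+\tau)$. But such a $v$ is a positive superposition of the functions $e^{\sqrt2\langle y,\theta\rangle}$ with $|\theta|=1$ \cite{CL}. Hence $|\nabla v|^2\le2v^2$, a contradiction.

\emph{Step 2: The boundary layer.}

Let $p\in\partial B$ have distance at least $2\sqrt\eps$ from $\Gamma$, say with $g_\eps(p)=1$. For small $\eps$, the function $v=1-u\ge0$ vanishes on $\partial B\cap B_{4\Lambda\eps}(p)$. It solves $\eps^2\Delta v=u(1+u)v$, a linear equation with bounded coefficients at scale $\eps$. The boundary Harnack inequality and the Hopf lemma give
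$$\sup_{B\cap B_{2\Lambda\eps}(p)}v\le c_\Lambda\,\eps|\partial_ru(p)|.$$
By gradient estimates, $e\le c_\Lambda\beta(p)$ on the segment $\{tp:1-\Lambda\eps\le t\le1\}$. The segments over the remaining points $p$ fill a volume at most $c\Lambda\eps^{3/2}$, where we use $e\le c/\eps$. Together with Step 1 this gives
\begin{equation}\label{xi}
\int_B\xi^+\le\tau E_\eps(u)+c_\tau\Big(\eps\int_{\partial B}\beta+\sqrt\eps\Big).
\end{equation}

Insert \eqref{xi} with $\tau=1$ into \eqref{poho}. By \eqref{data}, $E_\eps(u)$ and $\int\beta$ are bounded for small $\eps$. Since $\tau$ is arbitrary, \eqref{xi} now shows $\int\xi^+\to0$. The lemma follows from \eqref{poho} and \eqref{data}.
\end{proof}

We regard $V(u)$ as a varifold in $\R^{n+1}$ supported in $\overline B$. By Lemma \ref{upper}, any sequence of solutions with $\eps_j\to0$ has a subsequence for which $V(u_j)$ converges to a varifold $\overline V$. We call $\overline V$ a \emph{limit varifold}. By Theorem \ref{known}(2), $V=\overline V\llcorner B$ is integral and stationary in $B$.

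\begin{lemma}\label{hull}
Every limit varifold is supported in the convex hull $\conv\Gamma$.
\end{lemma}

\begin{proof}
Let $\ell(x)=\langle x,a\rangle-b$, with $|a|=1$, be negative on $\Gamma$. Since $\int_\Gamma x=0$, we have $b>0$. Take $X=\psi(\ell)a$, where $\psi=0$ on $(-\infty,0]$ and $\psi'>0$ on $(0,\infty)$. On $\partial B\cap\spt X$ we have $\langle X,x\rangle\ge0$, and $g_\eps=\pm1$ there for small $\eps$. So \eqref{stress} gives
$$\int_B\psi'(\ell)\,\frac\eps\sigma\big(|\nabla u|^2-\langle\nabla u,a\rangle^2\big)\le\int_B\psi'(\ell)\,\xi^+\to0 .$$
A point outside $\conv\Gamma$ lies in $\{\ell>0\}$ for two such functions $\ell$ with linearly independent vectors $a$. Hence $\int\eps|\nabla u|^2\to0$ over a neighborhood of that point.
\end{proof}

\subsection{Rigidity at the top level}
We write $|S|$ for the multiplicity one varifold of a hypersurface $S$.

\begin{proposition}\label{rigid}
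If $u_j$ are solutions with $\eps_j\to0$ and $E_{\eps_j}(u_j)\to\bm$, then $V(u_j)\to|C\cap B|$.
\end{proposition}

\begin{proof}
Let $\overline V$ be a subsequential limit and put $Z=\overline V+|C\setminus B|$. We must show $Z=|C|$.

\emph{Step 1: $Z$ is a stationary integral varifold and a cycle mod $2$.}

By Lemma \ref{upper}, $\int|\xi|\to0$ and $\int\beta\to0$. The last term in \eqref{stress} is bounded by $c(\int\beta)^{1/2}(\int e^\partial)^{1/2}$, so it tends to zero. Passing to the limit in \eqref{stress} gives
$$\delta\overline V(X)=\int_\Gamma\langle X,x\rangle=-\delta|C\setminus B|(X).$$
Thus $Z$ is stationary in $\R^{n+1}$. The monotonicity formula gives $\|Z\|(\Gamma)=0$. By Lemma \ref{hull}, $\|Z\|(\partial B)=0$, and so $Z$ is integral.

Extend $u_j$ by $\hat u_{\eps_j}$ and let $\Omega$ be the limit set from Theorem \ref{known}(1). The energy measures converge to $\|Z\|$, so the perimeter measure of $\Omega$ does not charge $\partial B$. By Theorem \ref{known}(2), the multiplicity of $Z$ is odd a.e.\ on $\partial^*\Omega$ and even a.e.\ elsewhere. So the mod $2$ flat chain associated to $Z$ has no boundary. By White \cite{Wh}, this property passes to limits of stationary integral varifolds, and in particular to all tangent cones of $Z$.

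\emph{Step 2: Tangent cones at the edge of the conical region.}

Let $r\le1$ be the smallest number such that $Z=|C|$ outside $\overline B_r$, and suppose $r>0$. The varifold $Z\llcorner\overline B_r$ is stationary away from $r\Gamma$. By the convex hull property \cite[\S19]{Si}, it is supported in $\conv(r\Gamma)$.

Fix $p\in\Gamma$, with unit normal $\nu$ in $\bS^n$. Let $P=T_p\Gamma$, so that $P^\perp$ is spanned by $p$ and $\nu$. For small $s>0$, the open spherical caps of radius $s$ centered at $a_\pm=p\cos s\pm\nu\sin s$ are disjoint from $\Gamma$. Hence $\conv(r\Gamma)\subset\{\langle x-rp,a_\pm\rangle\le0\}$. It follows that any tangent cone $K$ of $Z$ at $rp$ is the sum of the half-hyperplane $P+\R_+p$, with multiplicity one, and a varifold supported in the wedge
$$\{\langle x,a_+\rangle\le0\}\cap\{\langle x,a_-\rangle\le0\}.$$

We claim that $K$ is a sum of half-hyperplanes with edge $P$. The argument is Allard's \cite[\S5]{All2}. Let $y$ be the projection of $x$ to $P^\perp$, and let $J$ be the rotation of $P^\perp$ by $\pi/2$. The polar angle $\theta$ of $y$ has a single valued branch on a conical neighborhood of $\spt K\setminus P$. Test stationarity with $X=\varphi(|x|)\,\theta\,Jy$, where $\varphi\ge0$ has compact support. This is allowed since $|X|\le c|y|$ and $\|K\|(P)=0$. The field $Jy$ is Killing, $x$ is a.e.\ tangent to $K$, and $\langle x,Jy\rangle=0$. We therefore get
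$$\int\varphi(|x|)\,|y|^2\,|\nabla^K\theta|^2\,d\|K\|=0 .$$
So almost every tangent plane of $K$ contains $P$. Testing with vector fields parallel to $P$ shows that $K$ is invariant under translations along $P$. Thus $K$ is the product of $P$ with a stationary integral one-dimensional cone, which proves the claim.

\emph{Step 3: Parity.}

Let $e_1,\dots,e_q\in P^\perp$ be the unit directions of the half-hyperplanes in the wedge, repeated according to multiplicity and ordered by angle. They lie in an open half-plane. Stationarity gives $\sum e_i=-p$, and $q$ is odd by Step 1.

Let $e_*$ be the middle vector. For $i<(q+1)/2$, the vectors $e_i$ and $e_{q+1-i}$ lie on opposite sides of $e_*$ and make an angle less than $\pi$ with each other. Hence $\langle e_i+e_{q+1-i},e_*\rangle>0$. If $q\ge3$ this gives $|\sum e_i|>1$, which is impossible. (A count of this kind is used for boundary regularity in \cite{DR}.) So $q=1$, and $K$ is a hyperplane with multiplicity one.

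By Allard's theorem \cite{All1}, near $rp$ the varifold $Z$ is a connected real analytic hypersurface with multiplicity one. It contains an open piece of $C$, so $Z=|C|$ near $rp$. Near points of $\partial B_r\setminus r\Gamma$, both $Z$ and $|C|$ vanish. By compactness $Z=|C|$ outside a smaller ball, contrary to the choice of $r$. Hence $r=0$ and $Z=|C|$.
\end{proof}

\section{Regularity and proof of Theorem \ref{main}}

\subsection{Equivariant stability}
We only have a bound on the equivariant index. The next lemma is the Allen--Cahn form of the fact that equivariant stability implies stability \cite[\S4.1]{Ke}.

\begin{lemma}\label{gstable}
If a solution $u$ is unstable in an open set $U\subset B$, then $Q_u(\Phi)<0$ for some $G_0$-invariant $\Phi\in H^1_0(G_0U)$.
\end{lemma}

\begin{proof}
Take $\phi\in H^1_0(U)$ with $Q_u(\phi)<0$ and set $\Phi=\big(\sum_{g\in G_0}(\phi\circ g)^2\big)^{1/2}$. Then $|\nabla\Phi|^2\le\sum_g|\nabla(\phi\circ g)|^2$. Since $u$ is $G_0$-invariant, $Q_u(\Phi)\le|G_0|\,Q_u(\phi)<0$.
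\end{proof}

\begin{proposition}\label{smooth}
Let $\overline V$ be a limit varifold of solutions $u_j$ with $\ind_0u_j\le k$. Then $\spt\overline V\cap B$ is a smooth embedded minimal hypersurface.
\end{proposition}

\begin{proof}
We follow the annulus argument of \cite{Gu}. Fix $x\in B$. We consider only radii $r$ so small that $B_r(x)\subset B$ and the $G_0$-translates of $B_r(x)$ are equal or disjoint. Write $A(s,r)=B_r(x)\setminus\overline B_s(x)$.

We claim that there is an $r$ such that, for each $s\in(0,r)$, infinitely many $u_j$ are stable in $A(s,r)$. If not, we can successively choose $k+1$ disjoint annuli about $x$, in each of which $u_j$ is unstable for all large $j$. Their $G_0$-orbits are disjoint, so Lemma \ref{gstable} gives $\ind_0u_j\ge k+1$. This proves the claim.

By Theorem \ref{known}(3), $\spt\overline V$ is a smooth embedded stable minimal hypersurface in $B_r(x)\setminus\{x\}$. Thus $\overline V$ is a stationary integral varifold in $B_r(x)$ with stable regular part, and its singular set is $\cH^{n-2}$-null because $n\ge3$. As $n\le6$, the regularity theorem of Schoen--Simon \cite{SS} (see also \cite{Wi}) shows that the singular set is empty.
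\end{proof}

\subsection{Completion of the proof}
For each $i$, apply Proposition \ref{minmax} with $\eta=1/i$ and let $\eps\to0$ along a subsequence. We obtain a $G_0$-invariant limit varifold $\overline V_i$. By Proposition \ref{smooth}, $V_i=\overline V_i\llcorner B$ has smooth support in $B$.

For each $i$, choose one of these solutions with $\eps<1/i$ whose varifold is within $1/i$ of $\overline V_i$, in a metric for varifold convergence. By Lemma \ref{upper} the energies of the chosen solutions tend to $\bm$. Proposition \ref{rigid} then gives $\overline V_i\to|C\cap B|$. The limit has no mass on $\partial B$, so also
\begin{equation}\label{conv}
V_i\to|C\cap B|\quad\text{as varifolds in }\R^{n+1}.
\end{equation}

It remains to examine the boundary. By Lemma \ref{hull}, $\spt V_i\cap\partial B\subset\Gamma$. So $V_i$ is stationary in $\R^{n+1}\setminus\Gamma$, and $\|V_i\|(\Gamma)=0$. Allard's boundary regularity theorem \cite{All2} provides $\delta,r_0>0$ with the following property. If $p\in\Gamma\cap\spt V_i$ and
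$$\|V_i\|(B_r(p))\le\tfrac{1+\delta}2\,\omega_nr^n\quad\text{for some }r<r_0,$$
then near $p$ the varifold $V_i$ is a multiplicity one $C^{1,\alpha}$ hypersurface with boundary $\Gamma$, with estimates depending only on $r$ and $\Gamma$. Here $\omega_n$ is the volume of the unit $n$-ball. By \eqref{conv}, the mass bound holds for a fixed small $r$, all $p\in\Gamma$ and all large $i$. Thus $\Gamma\cap\spt V_i$ is open and closed in $\Gamma$.

There are no closed minimal hypersurfaces in $\R^{n+1}$, so every component of $\spt V_i\cap B$ accumulates on $\Gamma$. Since $\Gamma$ is connected, $\spt V_i$ contains all of $\Gamma$. Near $\Gamma$ it is a single sheet of multiplicity one. Hence $V_i=|\Sigma_i|$ for a connected hypersurface $\Sigma_i$ with $\partial\Sigma_i=\Gamma$, and $\Sigma_i$ is smooth up to the boundary by Schauder theory. This proves a.

Item b follows from \eqref{conv} and Allard's interior and boundary estimates. Finally, $C$ is unstable \cite{Sim}, so by scaling it is unstable in arbitrarily many disjoint annuli in $B\setminus\{0\}$. Smooth convergence on these annuli gives c. This completes the proof of Theorem \ref{main}. \qed

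\section{Cones over Lawson surfaces}

\subsection{The Lawson surfaces}
Put $a=m+1$ and $b=k+1$, and view $\bS^3$ as a subset of $\mathbb C^2$ with coordinates $(z,w)$. The sphere is divided into the tetrahedra
$$T_{jl}=\Big\{\tfrac{\pi j}a\le\arg z\le\tfrac{\pi(j+1)}a,\ \ \tfrac{\pi l}b\le\arg w\le\tfrac{\pi(l+1)}b\Big\},$$
where $j$ is taken mod $2a$ and $l$ mod $2b$. Call $T_{jl}$ \emph{even} if $j+l$ is even. The tetrahedron $T=T_{00}$ has two \emph{$z$-faces}, on which $\arg z$ is constant, and two \emph{$w$-faces}. The union of the $z$-faces meets the union of the $w$-faces in a geodesic quadrilateral $Q$.

Lawson \cite{La} showed that $Q$ bounds an embedded minimal disk $D$ whose interior lies in the interior of $T$. The half-turns about the edges of $Q$ generate the group $G$ of all maps
$$(z,w)\mapsto(\lambda z,\mu w)\quad\text{and}\quad(z,w)\mapsto(\lambda\bar z,\mu\bar w),\qquad\lambda^a=\mu^b=1 .$$
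This group permutes the $2ab$ even tetrahedra simply transitively. The images of $D$ form the surface $\xi_{m,k}$, whose area is therefore $2ab\,\cH^2(D)$. A half-turn about a geodesic contained in $\xi_{m,k}$ exchanges its two sides. So $\chi=1$ on maps of the first kind and $\chi=-1$ on maps of the second kind.

We first show that $D$ minimizes area among surfaces of all topological types. The proof rests on $D$ being a graph along a Killing field, a property also used by Kapouleas--Wiygul \cite{KW}. Let $v_*=-1$ on the $z$-faces and $v_*=1$ on the $w$-faces. Write $|Dv|(T)$ for the total variation of $v$ in the interior of $T$.

\begin{lemma}\label{calibrate}
Every $BV$ function $v:T\to\{\pm1\}$ satisfies
$$|Dv|(T)+\int_{\partial T}|v-v_*|\ge2\cH^2(D).$$
\end{lemma}

\begin{proof}
After rotating $z=x_1+ix_2$ and $w=y_1+iy_2$, we have
$$T=\big\{x_1\ge|x_2|\cot\tfrac\pi{2a},\ \ y_1\ge|y_2|\cot\tfrac\pi{2b}\big\}\cap\bS^3 .$$
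Let $R_s$ be the rotation by angle $s$ in the $(x_1,y_1)$-plane. An orbit that meets $T$ does so in an arc from a $w$-face to a $z$-face. This arc is a single point exactly when the orbit passes through $Q$.

Consider the set of $s\in(0,2\pi)$ for which $R_sD$ meets $D$. It is closed. By the previous paragraph, all intersection points are interior to both disks. The disks cannot agree on an open set, since by analytic continuation the agreement would reach $Q$. So they cross at every intersection point, and the set is also open. It does not contain $\pi$, because $R_\pi T\cap T=\emptyset$. Hence it is empty, and the disks $R_sD$ are pairwise disjoint.

The disk $D$ separates the $z$-faces from the $w$-faces, so it meets every orbit arc. The Jacobi field on $D$ generated by $R_s$ does not change sign and is not identically zero. By the strong maximum principle it has no interior zero. The interiors of the disks $R_sD$ therefore form a smooth minimal foliation of an open set containing $T\setminus Q$. Its unit normal $Y$ is divergence free.

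Let $N$ be the outer normal of $\partial T$. The divergence theorem applies because $Y$ is bounded and $Q$ has codimension two. It gives
$$\int_TY\cdot Dv+\int_{\partial T}(v_*-v)\langle Y,N\rangle=\int_{\partial T}v_*\langle Y,N\rangle .$$
The right side does not depend on $v$. Take $v$ constant on each side of $D$, with trace $v_*$. This shows that the right side has absolute value $2\cH^2(D)$. Since $|Y|=1$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{lawson}}
Let $\omega\subset\bS^3$ be an alternating set of finite perimeter and let $u=2\cdot\mathbf 1_\omega-1$. On $T$ define
$$u_1(z,w)=u(z,w),\qquad u_2(z,w)=u(\bar z,w).$$
The reflection in either $z$-face of $T$ differs from $(z,w)\mapsto(\bar z,w)$ by an element with $\chi=1$. So the trace of $u$ from the far side of a $z$-face is $u_2$. The reflection in either $w$-face differs from that map by an element with $\chi=-1$. So the trace from the far side of a $w$-face is $-u_2$. Every face of the tessellation belongs to exactly one even tetrahedron. Therefore
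$$\frac{2\Per(\omega)}{2ab}=|Du_1|(T)+|Du_2|(T)+\int_{z\text{-faces}}|u_1-u_2|+\int_{w\text{-faces}}|u_1+u_2| .$$
Put $v=-u_1u_2$. Then $|Dv|\le|Du_1|+|Du_2|$, while $|u_1-u_2|=|v+1|$ and $|u_1+u_2|=|v-1|$. Lemma \ref{calibrate} gives
$$\Per(\omega)\ge2ab\,\cH^2(D)=\cH^2(\xi_{m,k}).$$

Now let $\Omega\subset\R^4$ be alternating, with finite perimeter in $B_2$. Almost every slice $\Omega\cap\partial B_r$ is an alternating set of finite perimeter in $\partial B_r$. By the coarea formula,
$$\Per(\Omega;B_2)\ge\int_0^2r^2\,\cH^2(\xi_{m,k})\,dr=\Per(\Omega_0;B_2).$$
Thus the cone over $\xi_{m,k}$ is $G$-minimizing. \qed

\subsection{Further discussion}\label{further}
Rescaling $\Sigma_i$ at the largest scale on which it is not close to $C$ suggests a complete minimal hypersurface asymptotic to $C$. For the Clifford torus such a hypersurface exists by \cite{Al}. In general our index bound grows with $i$, and we cannot rule out singularities in the rescaled limit. We leave open whether a smooth complete example exists for $\xi_{m,k}$, and whether it can be taken to be a handlebody.

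The side-exchanging symmetry is essential to our argument. Without it, nothing that we know forces critical values to accumulate at $\bm$. It remains open whether every regular minimal cone in $\R^4$ is a multiplicity one limit of smooth minimal hypersurfaces.

\end{document}
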